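\documentclass[11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\U}{\mathsf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Mass Transport on the Circle and Cutoff for the Overhand Shuffle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the overhand shuffle has a cutoff. If a deck of $n$ cards is broken at each gap with a fixed probability $p$, the total variation cutoff occurs after $p^2n^2\log n/(2\pi^2(1-p))$ shuffles, with a window of order $n^2$ and a Gaussian profile. The separation cutoff occurs at twice this time, with a Gumbel profile. A circular deck mixes four times faster.

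The proof uses the monotone transport between lifts with equal means, introduced by Popescu for free functional inequalities on the circle, to compare the shuffle with the heat flow on a flat torus.
\end{abstract}

\maketitle

\section{Introduction}

Functional inequalities are a standard way of measuring how fast a Markov chain forgets its starting point. They often give the order of the mixing time, but its precise location requires sharp constants. Here we obtain such constants by mass transport, for the most familiar way of shuffling cards.

Take a deck of $n$ cards and a number $p\in(0,1)$. In an \emph{overhand shuffle}, each gap between consecutive cards is cut independently with probability $p$, and the resulting packets are stacked in the opposite order. Reversing the whole deck afterwards gives the equivalent rule
\[\tag{$OH(p)$}
\text{cut each gap with probability $p$ and reverse each packet in place.}
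\]
Since the law of the cuts is symmetric, the two rules give the same distances to the uniform measure $\U$ on the symmetric group $\Sn$. The second rule also makes sense for a \emph{circular} deck, which has $n$ gaps. If none of these is cut, we do nothing.

Let $g_t$ be the density with respect to $\U$ of the deck after $t$ shuffles. The total variation and separation distances are
\[
d(t)=\frac12\int|g_t-1|\,d\U\qquad\text{and}\qquad \mathrm{sep}(t)=\max_{\Sn}(1-g_t).
\]
There is a \emph{cutoff} at time $t_n$ if $d(\lfloor rt_n\rfloor)$ tends to $1$ for $r<1$ and to $0$ for $r>1$.

Pemantle \cite{Pem} showed that the mixing time lies between constant multiples of $n^2$ and $n^2\log n$. Jonasson \cite{Jon}, extending the eigenfunction method of Wilson \cite{Wil}, proved that $n^2\log n$ is the correct order. See \cite{DF} for background. To our knowledge, the constant and the existence of a cutoff have remained open.

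More is known for related chains. Lacoin proved cutoff for adjacent transpositions on a segment \cite{Lac1} and found the profile of the exclusion process on a cycle \cite{Lac2}. Recently, Defant \cite{Def} proved cutoff for adjacent transpositions on a cycle. There are also new cutoff theorems for exclusion processes by Chen \cite{Chen} and by Hermon, Kozma and Salez \cite{HKS}, and for the Rudvalis shuffle by Jiang \cite{Jiang}. In a suitable frame, all these chains perform one transposition at a time. One overhand shuffle is a product of order $n$ dependent transpositions, and the results just cited do not cover it.

We prove the following, for every fixed $p\in(0,1)$ and $c\in\R$. Let $\Phi$ be the standard normal distribution function. For the ordinary deck,
\begin{align}
d\left(\left\lfloor\frac{p^2n^2(\log n+c)}{2\pi^2(1-p)}\right\rfloor\right)&\longrightarrow 2\Phi\left(\frac{e^{-c/2}}{2}\right)-1,\label{i:tv}\\
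\mathrm{sep}\left(\left\lfloor\frac{p^2n^2(\log n+c)}{\pi^2(1-p)}\right\rfloor\right)&\longrightarrow 1-\exp(-e^{-c}).\label{i:sep}
\end{align}
For the circular deck, divide both times by $4$ and replace $e^{-c}$ by $2e^{-c}$. We also find the profiles in relative entropy, $L^2$ and $L^\infty$, and the asymptotics of the spectral gap. At the time in \eqref{i:sep} we obtain the asymptotic probability of every single arrangement of the deck. The statements are in Theorems~\ref{t:spec}, \ref{t:tv} and~\ref{t:sep}.

Our starting point is an idea of Popescu \cite[Section 7]{Pop}. He compares two measures on the circle by lifting them to the line so that their means agree, and then using the monotone map between the lifts. He regards this constraint as a trace of the passage from $U(n)$ to $SU(n)$. In his Poincar\'e inequality the same rotational degeneracy is reflected by a variance in place of the usual square norm of the derivative.

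We apply this construction to $n$ labelled points on a circle and to $n$ equally spaced sites. Lifts with equal means exist precisely on a translate $M$ of the maximal torus of $SU(n)$, and there the monotone map assigns to each configuration a permutation. The Dirichlet form of $M$ is the integral of
\[
\sum_a(\partial_aF)^2-\frac1n\Big(\sum_a\partial_aF\Big)^2,
\]
which has Popescu's correction term. For the ordinary deck we double the configuration by reflection, and the means then agree by symmetry. In both cases we obtain a functional inequality, with asymptotically sharp constant, between adjacent transpositions and the heat flow. It controls all the eigenvalues which matter at the cutoff time. A discrete Bochner formula then carries this information to the overhand shuffle.

Several ingredients come from elsewhere. The tiling of $M$ by permutations is the classical picture of alcoves. Karzanov and Khachiyan \cite{KK} used the analogous tiling of an order polytope to bound conductance. The expansion of the square of a generator in Section~\ref{S:5} is in the spirit of Knabe \cite{Kna}. Lemma~\ref{l:det} contains the detectability lemma of \cite{AALV}, with the proof of \cite{AAV}. The statistic in Section~\ref{S:7} is of Wilson's type. Approximating the density by an exponential tilt goes back to \cite{Lac2}, and our way of doing it, through a sharp $L^2$ bound and a scalar limit theorem, is close to \cite{Chen,Jiang}.

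Section~\ref{S:2} fixes the notation. Section~\ref{S:3} constructs the transport map, and Section~\ref{S:4} proves the functional inequality. The Bochner formula is in Section~\ref{S:5}, and its spectral consequences are in Section~\ref{S:6}. Section~\ref{S:7} contains the limit profiles. We close in Section~\ref{S:8} with a question about long packets.

\section{Preliminaries}\label{S:2}

We fix $p\in(0,1)$, put $q=1-p$ and assume that $n$ is large. The letter $C$ denotes a positive constant which does not depend on $n$ or on the functions involved.

The sites $1,\dots,n$ form a path or a cycle, according to the deck. The gap $j$ joins the sites $j$ and $j+1$. We treat the two decks together by setting
\[
\begin{array}{llll}
\text{path:}&\theta=\pi/n,& m=1,&\psi(x)=\sqrt2\cos(\theta(x-\tfrac12)),\\[2pt]
\text{cycle:}&\theta=2\pi/n,& m=2,&\psi(x)=\sqrt2(\cos\theta x,\sin\theta x).
\end{array}
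\]
Thus $\psi(x)\in\R^m$, $\sum_x\psi(x)=0$, and $\frac1n\sum_x\psi(x)\psi(x)^T$ is the identity matrix. We also set
\[
\ell=2\pi/\theta,\qquad D=q/p^2,\qquad \lambda=D\theta^2.
\]

A state $\sigma\in\Sn$ sends each card $a$ to its site $\sigma(a)$. Permutations of the sites act unitarily on the real space $L^2(\U)$ by $(wf)(\sigma)=f(w^{-1}\sigma)$. Let $s_j$ be the transposition across the gap $j$, and put
\[
d_j=1-s_j,\qquad H=\sum_jd_j,\qquad \cE(f)=\langle f,Hf\rangle=\frac12\sum_j\|d_jf\|^2.
\]

An \emph{interval} $I$ consists of $|I|$ consecutive sites and the $|I|-1$ gaps between them. The notation $j\in I$ refers to these gaps. Let $w_I$ be the reversal of $I$ and let $H_I=\sum_{j\in I}d_j$. Let $Q_I$ be the orthogonal projection onto the complement of the functions invariant under all permutations of $I$. Adjacent transpositions on a path with $k$ sites have spectral gap $2-2\cos(\pi/k)$ (see \cite{Bac} or \cite{CLR}). Hence
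\begin{equation}\label{e:gap}
Q_I\le|I|^2H_I,\qquad\text{and}\qquad \|f\|^2\le n^2\cE(f)\quad\text{if }\textstyle\int f\,d\U=0.
\end{equation}

One shuffle replaces $\sigma$ by $w\sigma$, where $w=\prod_Iw_I$ and the product is over the packets. Since $w$ is an involution, the transition operator $K=\E w$ is self-adjoint. We put $B=1-K$. The eigenvalues of $H$ and $B$, in increasing order and with multiplicity, are $\lambda_k(H)$ and $\lambda_k(B)$, $1\le k\le n!$.

Let $p_I$ be the probability that $I$ is a packet. For $j\in I$, let $n_I(j)$ be the product of the numbers of sites of $I$ on the two sides of $j$.

\begin{proposition}\label{p:basic}
\begin{enumerate}
\item We have $p_I\le q^{|I|-1}$. Two disjoint intervals $I,J$ are both packets with probability at most $q^{|I|+|J|-2}$.
\item The number $D_j=\sum_{I\ni j}p_In_I(j)$ equals $D(1-q^j)(1-q^{n-j})$ on the path and $D+O(e^{-n/C})$ on the cycle.
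\item Uniformly in $x$, we have $\E\psi(w(x))=\xi\psi(x)+O(e^{-n/C})$, where
\[
\xi=\frac1{1+D(2-2\cos\theta)}=1-\lambda+O(n^{-4}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}
\item The gaps inside a packet are uncut.
\item On the path, the gap $j$ is uncut with probability $q$. Given this, the two sides of its packet have independent sizes with means $(1-q^j)/p$ and $(1-q^{n-j})/p$. On the cycle, the packet of a given site can be coupled with the corresponding packet on $\Z$ outside an event of probability $O(q^{n/2})$.
\item Write $w(x)=x+Y-X$, where $X$ and $Y$ count the sites of the packet to the left and to the right of $x$. Let $\zeta=e^{i\theta}$. On $\Z$ these are independent geometric variables, and $\E\zeta^{Y-X}=p^2/|1-q\zeta|^2=\xi$. The same coupling settles the cycle. On the path they are independent and truncated, and
\[
\E\zeta^{-X}=\frac{p+q^x\zeta^{1-x}(1-\zeta^{-1})}{1-q\zeta^{-1}},\qquad
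\E\zeta^{Y}=\frac{p+q^{n+1-x}\zeta^{n-x}(1-\zeta)}{1-q\zeta}.
\]
Multiply these by each other and by $\zeta^{x-1/2}$. As $\zeta^n=-1$, the two cross terms are purely imaginary. The real part is therefore $\xi\cos(\theta(x-\frac12))+O(q^n)$.\qedhere
\end{enumerate}
\end{proof}

\section{Monotone transport with equal means}\label{S:3}

We now realize $\Sn$ as a quotient of a flat torus $M$, whose Haar probability measure is denoted by $\nu$.

\begin{definition}
For the cycle, let
\[
M=\Big\{z\in(\R/n\Z)^n:\ \sum_az_a=\sum_{x=1}^nx\ \ \mathrm{mod}\ n\Big\}.
\]
If $z\in M$ has distinct coordinates, list all their lifts to $\R$ in increasing order as $(y_x)_{x\in\Z}$, with the indices chosen so that
\begin{equation}\label{e:mean}
\sum_{x=1}^n(y_x-x)=0.
\end{equation}
Set $\sigma_z(a)=x$ mod $n$ if $y_x$ is a lift of $z_a$.

For the path, let $M=(\R/2n\Z)^n$. Let $|z_a|\in[0,n]$ be the distance from $z_a$ to $0$, and let $\sigma_z(a)$ be the rank of $|z_a|$ among $|z_1|,\dots,|z_n|$.
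\end{definition}

Condition \eqref{e:mean} is the equality of means from \cite{Pop}. It determines the indices uniquely: for any increasing enumeration the sum belongs to $n\Z$, and shifting the indices by one changes it by $n$. For the path, $\sigma_z$ is the monotone matching of the $2n$ points $\pm z_a$ to the $2n$ points $\pm(x-\frac12)$, with both lifted to $[-n,n]$, where both have mean zero.

We identify $f:\Sn\to\R$ with the function $z\mapsto f(\sigma_z)$. The tangent space of $M$ is $\one^\perp$ for the cycle and $\R^n$ for the path. If $Z$ is a standard Gaussian vector in this space, the heat semigroup is
\[
P_\tau F(z)=e^{\tau\Delta}F(z)=\E F(z+\sqrt{2\tau}Z).
\]
Let $\mu_1\le\mu_2\le\cdots$ be the eigenvalues of $-\Delta$. For the path we restrict $\Delta$ to functions which are even in each variable, a class containing all functions of $\sigma_z$.

The \emph{roots} are the vectors $\alpha=e_a-e_b$ for the cycle and $\alpha=e_a\pm e_b$ for the path, where $a<b$. They are tangent to $M$. The \emph{wall} of $\alpha$ is $\{\alpha\cdot z\in\ell\Z\}$. It carries the measure $\omega_\alpha=\delta_{\ell\Z}(\alpha\cdot z)\,\nu$, which has mass $1/\ell$.

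\begin{proposition}\label{p:tr}
\begin{enumerate}
\item If $F$ is bounded and invariant under permutations of the coordinates, then $\int fF\,d\nu=\int f\,d\U\int F\,d\nu$. In particular, $L^2(\U)$ embeds isometrically in $L^2(\nu)$.
\item Let $J_\alpha$ be the jump of $f$ across the wall of $\alpha$, in the direction of $\alpha$. Then, as distributions,
\[
\nabla f=\sum_\alpha J_\alpha\,\alpha\,\omega_\alpha,\qquad\text{and}\qquad\sum_\alpha\int J_\alpha^2\,d\omega_\alpha\le\cE(f).
\]
\item If $s=\log n+c+o(1)$, then $\limsup_n\sum_ke^{-s\mu_k/\theta^2}\le\exp(me^{-c})$.
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}
\item Relabelling the cards by $\rho$ preserves $\nu$ and $F$, and it changes $\sigma_z$ into $\sigma_z\rho$. Average over $\rho$.

\item The ordered points depend continuously on $z$. On the cycle this is because the sum in \eqref{e:mean} cannot change along a continuous motion. So $\sigma_z$ is locally constant off the walls, and crossing a generic point of a wall exchanges two cards at adjacent sites. This gives the formula for $\nabla f$. It also assigns to almost every point of a wall an edge $\{\sigma,s_j\sigma\}$ of the Cayley graph.

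The measure $\sum_\alpha\omega_\alpha$ has mass $(n-1)/2$ for both decks. We claim that it gives equal mass to all edges. By relabelling, the mass of $\{\sigma,s_j\sigma\}$ depends only on $j$. On the cycle, the translation $z\mapsto z+\one$ preserves $M$ and each $\omega_\alpha$, and it adds $1$ to every $\sigma_z(a)$. So the mass does not depend on $j$. On a wall for the path, the $n-1$ distinct values of $|z_a|$ are independent and uniform, so the rank $j$ of the double value is uniform. This proves the claim.

Thus $\sum_\alpha\int J_\alpha^2d\omega_\alpha$ is $(n-1)/2$ times the average squared increment of $f$ along an edge. The form $\cE(f)$ is the same average times half the number of gaps, and there are at least $n-1$ gaps.

\item For the path, the eigenvalues are $\theta^2|v|^2$ with $v\in\Z_{\ge0}^n$. The sum is $(\sum_{k\ge0}e^{-sk^2})^n$, which tends to $\exp(e^{-c})$.

For the cycle, they are $\theta^2\sum_a(v_a-\bar v)^2$ with $v\in\Z^n/\Z\one$, where $\bar v$ is the mean of the $v_a$. Since $\sum_a(v_a-u)^2=\sum_a(v_a-\bar v)^2+n(u-\bar v)^2$, the sum equals
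\[
\sqrt{\frac{sn}\pi}\int_{-1/2}^{1/2}\Big(\sum_{k\in\Z}e^{-s(k-u)^2}\Big)^ndu.
\]
Uniformly for $|u|\le1/2$, the inner sum is at most $e^{-su^2}\big(1+(2+o(1))e^{-s}\cosh 2su\big)$. Also $\cosh2su\le1+4u^2(\cosh s-1)\le1+2u^2e^s$. The integrand is therefore at most $\exp(2e^{-c}+o(1)-(s-5)nu^2)$, and the Gaussian integral gives the result.\qedhere
\end{enumerate}
\end{proof}

\section{A functional inequality for the heat flow}\label{S:4}

A function of $\sigma_z$ is discontinuous, so its Dirichlet energy on $M$ is infinite unless it is constant. After a little smoothing, however, this energy is bounded by the discrete one, with a constant close to $1$.

\begin{theorem}\label{t:heat}
For $1\le\tau\le n^2$ and every $f:\Sn\to\R$,
\begin{equation}\label{e:heat}
\frac{\|f\|^2-\|P_\tau f\|^2}{2\tau}\le\big(1+C\tau^{-1/4}\log n\big)\,\cE(f).
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $f$ has mean zero. For $0<\tau\le n^2$, put $V=\nabla P_\tau f$ and $\mathcal I(\tau)=\int|V|^2d\nu$. Since $|\alpha|^2=2$, we have $P_\tau\omega_\alpha=G_\tau(\alpha\cdot z)\nu$, where
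\[
G_\tau(u)=\frac1{\sqrt{8\pi\tau}}\sum_{k\in\Z}e^{-(u+k\ell)^2/8\tau}.
\]
This kernel is positive and positive definite, and it has mean $1/\ell$ on $\R/\ell\Z$. Moreover $2G_\tau\le\kappa:=3\tau^{-1/2}$.

By Proposition~\ref{p:tr}(2), $\mathcal I(\tau)=\sum_\alpha\int J_\alpha P_\tau(\alpha\cdot V)\,d\omega_\alpha$. The inequalities of Cauchy--Schwarz and Jensen give
\begin{equation}\label{e:cs}
\mathcal I(\tau)^2\le\cE(f)\int\sum_\alpha G_\tau(\alpha\cdot z)(\alpha\cdot V)^2\,d\nu.
\end{equation}
Let $R(z)=\max_a\sum_bG_\tau(z_a-z_b)$. For the path, the indices here run over $\pm1,\dots,\pm n$, with $z_{-a}=-z_a$ and $V_{-a}=-V_a$. Positive definiteness yields
\[
\frac12\sum_{a,b}G_\tau(z_a-z_b)(V_a-V_b)^2
=\sum_aV_a^2\sum_bG_\tau(z_a-z_b)-\sum_{a,b}G_\tau(z_a-z_b)V_aV_b
\le R\sum_aV_a^2.
\]
For the cycle, the left side is the integrand in \eqref{e:cs}. For the path, it is at least twice that integrand, while $\sum_aV_a^2=2|V|^2$. In both cases,
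\begin{equation}\label{e:R}
\mathcal I(\tau)^2\le\cE(f)\int R\,|V|^2d\nu.
\end{equation}

Next we show that $R$ rarely exceeds $1$ by much. Fix $a$ and condition on $z_a$. Then $\sum_bG_\tau(z_a-z_b)\le\kappa+Y$, where $Y$ is a sum of at most $n$ independent variables, each with values in $[0,\kappa]$ and mean $1/n$. For the cycle, this follows by separating the term $b=a$ and one other term, because any $n-1$ coordinates are independent and uniform. For the path, separate the terms $b=\pm a$ and group each other $b$ with $-b$.

For $0<r\le1$ we get $\E e^{rY/\kappa}\le e^{(r+r^2)/\kappa}$. Take $r=\min(1,\sqrt\kappa)$ and put $\eta=\kappa/r=\max(\kappa,\sqrt\kappa)$. There are at most $n$ different sums in the definition of $R$, so $\int e^{(R-1)/\eta}d\nu\le e^2n$. Consequently the function $F=(R-1-3\eta\log n)_+$ satisfies
\[
\int F\,d\nu\le e^2\eta n^{-2}.
\]

The formula $V=(2\tau)^{-1/2}\E[Zf(z+\sqrt{2\tau}Z)]$ shows that $|V|^2\le P_\tau(f^2)/2\tau$. The function $P_\tau F$ is invariant under permutations of the coordinates. Proposition~\ref{p:tr}(1) and \eqref{e:gap} therefore give
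\[
\int F|V|^2d\nu\le\frac1{2\tau}\int f^2P_\tau F\,d\nu=\frac{\|f\|^2}{2\tau}\int F\,d\nu\le\frac{4\eta}\tau\cE(f).
\]
We insert $R\le1+3\eta\log n+F$ in \eqref{e:R} and solve the resulting quadratic inequality:
\[
\mathcal I(\tau)\le\big(1+3\eta\log n+2\sqrt{\eta/\tau}\big)\cE(f).
\]
Finally, $\eta\le C(\tau^{-1/2}+\tau^{-1/4})$ and $\|f\|^2-\|P_\tau f\|^2=2\int_0^\tau\mathcal I$. Integration gives \eqref{e:heat}.
\end{proof}

\begin{corollary}\label{c:eig}
For all $k\le n!$, we have $\lambda_k(H)\ge(1-Cn^{-1/10})\min(\mu_k,n^{-9/10})$.
\end{corollary}

\begin{proof}
The span of the first $k$ eigenfunctions of $H$ contains a unit vector $f$ orthogonal to the first $k-1$ eigenfunctions of $-\Delta$. Put $u=\min(\mu_k,n^{-9/10})$. Then $\cE(f)\le\lambda_k(H)$ and $\|P_\tau f\|^2\le e^{-2\tau u}$. So the left side of \eqref{e:heat} is at least $u(1-\tau u)$. Take $\tau=n^{4/5}$.
\end{proof}

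\section{A Bochner formula for packets}\label{S:5}

In this section we show that $B$ agrees with $DH$ up to terms of second order. Put $c_{ii}=2$, put $c_{ij}=-1$ if the gaps $i\ne j$ share a site, and put $c_{ij}=0$ otherwise. For $h\in L^2(\U)$, define
\[
h_{ij}=(d_id_j-c_{ij}d_i)h.
\]
These play the role of second derivatives. The Taylor remainder of a reversal is the self-adjoint operator
\[
T_I=1-w_I-\sum_{j\in I}n_I(j)\,d_j.
\]
It satisfies $T_I=Q_IT_IQ_I$ and $\|T_I\|\le|I|^3$.

\begin{proposition}\label{p:boch}
For every $h$ the following hold.
\begin{enumerate}
\item $\sum_{i,j}\|h_{ij}\|^2\le6\|Hh\|^2$. On the path, also $\|d_1h\|^2+\|d_{n-1}h\|^2\le2\|Hh\|^2$.
\item $\sum_Ip_I|I|\,\|T_Ih\|^2\le C\|Hh\|^2$.
\item $\sum_{I\cap J=\emptyset}q^{|I|+|J|}|I|^3|J|^3\|Q_IQ_Jh\|^2\le C\|Hh\|^2$.
\item $\sum_j|D_j-D|\,\|d_jh\|\le C\|Hh\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
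\begin{enumerate}
\item Since $d_i^2=2d_i$, we have $h_{ii}=0$. When $c_{ij}=-1$, set $\Theta_{ij}=d_i+d_j+d_id_j+d_jd_i$. Expanding the square gives
\begin{equation}\label{e:boch}
H^2=\sum_{\{i,j\}:\,c_{ij}=-1}\Theta_{ij}+\sum_{(i,j):\,c_{ij}=0}d_id_j+\partial,
\end{equation}
where $\partial=d_1+d_{n-1}$ on the path and $\partial=0$ on the cycle. If $c_{ij}=0$, then $d_i$ and $d_j$ commute and $\|h_{ij}\|^2=4\langle h,d_id_jh\rangle$.

If $c_{ij}=-1$, we claim that $\|h_{ij}\|^2\le3\langle h,\Theta_{ij}h\rangle$. It suffices to check this in the irreducible representations of the group $\mathfrak S_3$ generated by $s_i$ and $s_j$. In the trivial one both sides vanish. In the sign representation both are $36\|h\|^2$. In the two-dimensional one, $d_i=uu^T$ and $d_j=vv^T$, with $|u|^2=|v|^2=2$ and $u\cdot v=-1$. Then $d_id_j+d_i=u(u-v)^T$ and $\Theta_{ij}=(u-v)(u-v)^T$, which proves the claim.

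All terms in \eqref{e:boch} are thus nonnegative, and both assertions follow.

\item Number the sites of $I$ as $1,\dots,k$, and put $\Sigma_I=\sum_{i,j\in I}\|h_{ij}\|$. Let $\beta_j=e_{j+1}-e_j\in\R^k$, and define a linear map $u$ on the span of these vectors by $u(\beta_j)=d_jh$. Since $s_i\beta_j=\beta_j-c_{ij}\beta_i$, the definition of $h_{ij}$ reads
\[
s_iu(\beta_j)=u(s_i\beta_j)-h_{ij}.
\]
Every $\beta=e_y-e_x$ has coefficients in $\{0,\pm1\}$ in the basis $(\beta_j)$. By induction on $r$ and unitarity, for any product $\rho$ of $r$ generators $s_i$, $i\in I$,
\begin{equation}\label{e:root}
\|\rho\,u(\beta)-u(\rho\beta)\|\le r\,\Sigma_I.
\end{equation}
Take a reduced word $w_I=s_{i_1}\cdots s_{i_r}$, where $r=k(k-1)/2$. Telescoping gives
\[
(1-w_I)h=\sum_{l=1}^rs_{i_1}\cdots s_{i_{l-1}}u(\beta_{i_l}).
\]
The vectors $s_{i_1}\cdots s_{i_{l-1}}\beta_{i_l}$ run once through all $e_y-e_x$ with $x<y$, because the reversal inverts every pair. Their sum is $\sum_jn_I(j)\beta_j$. By \eqref{e:root}, $\|T_Ih\|\le k^4\Sigma_I$, and so
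\[
\|T_Ih\|^2\le k^{10}\sum_{i,j\in I}\|h_{ij}\|^2.
\]
A gap belongs to at most $k$ intervals of size $k$, and $p_I\le q^{k-1}$. Summing over $I$ and using (1) gives the result.

\item Operators belonging to disjoint intervals commute. By \eqref{e:gap},
\[
\|Q_IQ_Jh\|^2\le|I|^2|J|^2\langle h,H_IH_Jh\rangle=\frac{|I|^2|J|^2}4\sum_{i\in I,\,j\in J}\|h_{ij}\|^2.
\]
Now sum as in (2).

\item On the cycle, \eqref{e:gap} gives $\|d_jh\|^2\le2\cE(h)\le2n^2\|Hh\|^2$, while $D_j-D$ is exponentially small in $n$. On the path, apply \eqref{e:root} to $I=\{1,\dots,j+1\}$ and a permutation taking $\beta_1$ to $\beta_j$. Together with (1), this gives
\[
\|d_jh\|\le\|d_1h\|+(j+1)^2\Sigma_I\le Cj^3\|Hh\|.
\]
By symmetry, $\|d_jh\|\le C(n-j)^3\|Hh\|$. It remains to use $|D_j-D|\le D(q^j+q^{n-j})$.\qedhere
\end{enumerate}
\end{proof}

\begin{theorem}\label{t:second}
We have $B\le CH$. Moreover, the operator $\cR=B-DH$ satisfies
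\begin{equation}\label{e:second}
\|\cR h\|\le C\|Hh\|\qquad\text{and}\qquad|\langle f,\cR h\rangle|\le C\,\cE(f)^{1/2}\|Hh\|
\end{equation}
for all $f$ and $h$.
\end{theorem}

\begin{proof}
Given the cuts, the operators $(1-w_I)/2$ associated with the packets are commuting projections, and $(1-w_I)/2\le Q_I$. Their sum $\cN$ has nonnegative integer eigenvalues, and $w=(-1)^{\cN}$. Put
\[
A=\E[2\cN]=\sum_Ip_I(1-w_I).
\]
Then $A-B=\E\big[4\lfloor\cN/2\rfloor\big]\ge0$. By \eqref{e:gap},
\begin{equation}\label{e:A}
\tfrac12\langle f,Af\rangle\le\sum_Ip_I\|Q_If\|^2\le C\cE(f).
\end{equation}
This proves $B\le CH$. We establish \eqref{e:second} separately for the three terms of
\[
\cR=-(A-B)+\sum_Ip_IT_I+\sum_j(D_j-D)d_j.
\]

For the first term, use $(4\lfloor\cN/2\rfloor)^2\le8\cN(\cN-1)\le8\sum_{I\ne J}Q_IQ_J$, where the sum is over packets. Propositions~\ref{p:basic}(1) and~\ref{p:boch}(3) give
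\[
\E\big\|4\lfloor\cN/2\rfloor h\big\|^2\le C\|Hh\|^2.
\]
Jensen's inequality gives the first bound. In the scalar product with $\lfloor\cN/2\rfloor h$, we may replace $f$ by $1_{\{\cN\ge1\}}f$. Since $\E\|1_{\{\cN\ge1\}}f\|^2\le\frac12\langle f,Af\rangle$, the second bound follows from \eqref{e:A}.

For the second term, $|\langle f,T_Ih\rangle|\le\|Q_If\|\|T_Ih\|$. The second bound follows from Cauchy--Schwarz, \eqref{e:A} and Proposition~\ref{p:boch}(2). For the first bound, expand
\[
\Big\|\sum_Ip_IT_Ih\Big\|^2=\sum_{I,J}p_Ip_J\langle T_Ih,T_Jh\rangle.
\]
If $I$ and $J$ are disjoint, the scalar product is at most $|I|^3|J|^3\|Q_IQ_Jh\|^2$, and Proposition~\ref{p:boch}(3) applies. At most $|I|$ packets meet $I$, so $\sum_{J\cap I\ne\emptyset}p_J\le|I|$. The other pairs therefore contribute at most $\sum_Ip_I|I|\|T_Ih\|^2\le C\|Hh\|^2$.

For the third term, use Proposition~\ref{p:boch}(4) and $|\langle f,d_jh\rangle|=\frac12|\langle d_jf,d_jh\rangle|\le\cE(f)^{1/2}\|d_jh\|$.
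\end{proof}

\section{The spectrum of the overhand shuffle}\label{S:6}

Theorem~\ref{t:second} is useful for functions of small energy. We first check that a function which is barely contracted by $K$ is close to such a function.

\begin{lemma}\label{l:det}
For every $f$ there is $\tilde f$ such that
\[
\|f-\tilde f\|^2+\cE(\tilde f)\le C\big(\|f\|^2-\|Kf\|^2\big).
\]
\end{lemma}

\begin{proof}
Divide the gaps into five classes, possibly empty, so that two gaps in the same class are at distance at least $3$. Let $\Pi_r$ be the product of the commuting projections $1-d_j/2$ over the class $r$.

Fix $r$, and call a gap in this class free if all its neighbouring gaps are cut. These events are independent, have probability at least $p^2$, and depend only on gaps outside the class. Condition on all gaps other than the free ones. The conditional mean of $w$ is a unitary operator times $\prod_{j\text{ free}}(p+qs_j)$. Since $(p+qs_j)^2=1-2pq\,d_j$, Jensen's inequality gives
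\[
\|Kf\|^2\le\Big\langle f,\prod_{j\text{ in class }r}(1-2p^3q\,d_j)f\Big\rangle\le\|f\|^2-4p^3q\|(1-\Pi_r)f\|^2.
\]
Thus $\delta=\sum_r\|(1-\Pi_r)f\|$ satisfies $\delta^2\le C(\|f\|^2-\|Kf\|^2)$.

Put $\tilde f=\Pi_5\cdots\Pi_1f$. By the triangle inequality and induction, both $\|f-\Pi_r\cdots\Pi_1f\|$ and $\|(1-\Pi_r)\Pi_{r-1}\cdots\Pi_1f\|$ are at most $\sum_{l\le r}\|(1-\Pi_l)f\|$. Hence
\[
\|f-\tilde f\|\le\delta\qquad\text{and}\qquad\|f\|^2-\|\tilde f\|^2\le5\delta^2.
\]

To bound the energy we follow \cite{AAV}. List the projections $d_j/2$, class by class, as $b_1,b_2,\dots$. Set $f_0=f$ and $f_l=(1-b_l)f_{l-1}$. The last vector is $\tilde f$, and $\sum_l\|b_lf_{l-1}\|^2=\|f\|^2-\|\tilde f\|^2$. We have $b_if_i=0$. Passing from $f_{l-1}$ to $f_l$ does not increase $\|b_i\,\cdot\,\|$ if $b_l$ commutes with $b_i$, and otherwise increases it by at most $\|b_lf_{l-1}\|$. Each projection commutes with all but at most two others. Therefore
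\[
\cE(\tilde f)=2\sum_i\|b_i\tilde f\|^2\le8\sum_l\|b_lf_{l-1}\|^2\le40\delta^2.\qedhere
\]
\end{proof}

\begin{theorem}\label{t:spec}
\begin{enumerate}
\item $K\ge-1+1/C$.
\item For all $k\le n!$, we have $\lambda_k(B)\ge(1-Cn^{-1/10})\,D\min(\mu_k,n^{-9/10})$.
\item The spectral gap of the overhand shuffle is $\lambda(1+O(n^{-1/10}))$.
\item If $2\lambda t=\log n+c+o(1)$, then $\limsup_n\|g_t\|^2\le\exp(me^{-c})$.
\end{enumerate}
\end{theorem}

\begin{proof}
\begin{enumerate}
\item Since $0\le B\le2$ and $B\le CH$, Lemma~\ref{l:det} gives
\[
\langle f,Bf\rangle\le2\langle\tilde f,B\tilde f\rangle+4\|f-\tilde f\|^2\le C\langle f,(1-K^2)f\rangle.
\]
Apply this to an eigenfunction with eigenvalue different from $1$.

\item Fix $f$ and put $b=\langle f,Bf\rangle$. As $1-K^2\le2B$, Lemma~\ref{l:det} gives $\|f-\tilde f\|^2+\cE(\tilde f)\le Cb$. Let $\epsilon=n^{-3/5}$ and $h=1_{\{H\le\epsilon\}}f$. Then $\|Hh\|^2\le\epsilon\cE(h)$ and
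\begin{equation}\label{e:high}
\|f-h\|\le\|f-\tilde f\|+\big(\cE(\tilde f)/\epsilon\big)^{1/2}\le C\sqrt{b/\epsilon}.
\end{equation}
Use the first bound of \eqref{e:second} against $f-\tilde f$, and the second against $\tilde f$ and against $h$. This gives
\[
|\langle f,\cR h\rangle|\le C\sqrt{\epsilon b\,\cE(h)},\qquad\langle h,Bh\rangle\le(D+C\sqrt\epsilon)\cE(h).
\]
By Cauchy--Schwarz for the form of $B$,
\[
D\cE(h)=\langle f,Bh\rangle-\langle f,\cR h\rangle\le(\sqrt D+C\sqrt\epsilon)\sqrt{b\,\cE(h)}.
\]
So $D\cE(h)\le(1+C\sqrt\epsilon)b$. Together with \eqref{e:high}, this yields
\[
D\langle f,\min(H,n^{-9/10})f\rangle\le D\cE(h)+Dn^{-9/10}\|f-h\|^2\le(1+Cn^{-3/10})\langle f,Bf\rangle.
\]
The min-max principle and Corollary~\ref{c:eig} complete the proof.

\item We have $\mu_2=\theta^2$ for the path and $\mu_2=\theta^2(1-1/n)$ for the cycle, so (2) gives the lower bound. For the upper bound, use a component of $\psi(\sigma(1))$ as a test function, together with Proposition~\ref{p:basic}(3).

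\item For a symmetric random walk on a group, $\|g_t\|^2=\Tr K^{2t}$. By (1), the negative eigenvalues contribute at most $n!\,e^{-t/C}$. By (2), the others contribute at most
\[
\sum_k\exp\big(-2t(1-Cn^{-1/10})D\mu_k\big)+n!\exp(-tDn^{-9/10}).
\]
As $t$ has order $n^2\log n$, both terms containing $n!$ tend to zero. Proposition~\ref{p:tr}(3) applies to the remaining sum, with $s=2\lambda t(1-Cn^{-1/10})=\log n+c+o(1)$.\qedhere
\end{enumerate}
\end{proof}

\section{Cutoff and limit profiles}\label{S:7}

\subsection{A central limit theorem}
We write $\sigma_t$ for the deck at time $t$. Given $v_1,\dots,v_n\in\R^m$, set
\[
S_v(\sigma)=\frac1{\sqrt n}\sum_av_a\cdot\psi(\sigma(a)).
\]

\begin{proposition}\label{p:clt}
Assume that the $v_a$ are bounded uniformly in $a$ and $n$, that $\sum_av_a=0$, and that $\frac1n\sum_a|v_a|^2\to\varsigma^2$. Let $2\lambda t=\log n+c+o(1)$.
\begin{enumerate}
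\item If $\sigma_0$ is the identity or has law $\U$, then $S_v(\sigma_t)-\xi^tS_v(\sigma_0)$ converges in law to $N(0,\varsigma^2)$.
\item Under $\U$, the variable $S_v$ converges in law to $N(0,\varsigma^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $S=S_v$. A direct computation gives $\|S\|^2=\frac1{n-1}\sum_a|v_a|^2\to\varsigma^2$. Since $\xi^t\to0$, the stationary case of (1) implies (2).

For (1), let $X_r=S(\sigma_{r+1})-KS(\sigma_r)$. These are martingale differences. Proposition~\ref{p:basic}(3) gives $KS=\xi S+O(e^{-n/C})$, so
\[
S(\sigma_t)-\xi^tS(\sigma_0)=\sum_{r<t}\xi^{t-1-r}X_r+o(1).
\]
We use the martingale central limit theorem \cite[Section 3.2]{HH}: the sum converges to $N(0,\varsigma^2)$ provided that Lindeberg's condition holds and the sum of the conditional variances tends to $\varsigma^2$ in probability.

Let $I_x$ be the packet containing $x$, taken to be the whole deck if there is no cut. Put $Y_x=\psi(w(x))-\psi(x)$, so that $|Y_x|\le C|I_x|/n$. Outside an event of probability at most $Cnq^{\log^2n}$, all packets have size at most $\log^2n$, and then $|X_r|\le Cn^{-1/2}\log^2n$. We always have $|X_r|\le C\sqrt n$. Since $t$ is polynomial in $n$, Lindeberg's condition follows.

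The conditional variance of $X_r$ is $\Gamma(\sigma_r)$, where
\[
\Gamma(\sigma)=\frac1n\sum_{x,y}v_{\sigma^{-1}(x)}^T\,\mathrm{Cov}(Y_x,Y_y)\,v_{\sigma^{-1}(y)}.
\]
Let $k=\lfloor\mathrm{dist}(x,y)/3\rfloor$. The variables $Y_x1_{\{|I_x|\le k\}}$ and $Y_y1_{\{|I_y|\le k\}}$ depend on disjoint sets of gaps. Packet sizes have exponential tails, so
\[
\|\mathrm{Cov}(Y_x,Y_y)\|\le Cn^{-2}e^{-\mathrm{dist}(x,y)/C}.
\]
Thus $\Gamma\le Cn^{-2}$, and any transposition changes $\Gamma$ by at most $Cn^{-3}$. Revealing a uniform permutation card by card writes $\Gamma-\bar\Gamma$, where $\bar\Gamma=\int\Gamma\,d\U$, as a sum of $n$ martingale differences bounded by $Cn^{-3}$. Hence $\|\Gamma-\bar\Gamma\|\le Cn^{-5/2}$. By stationarity,
\[
\bar\Gamma=\|S\|^2-\|KS\|^2=(1-\xi^2)(\varsigma^2+o(1)),\qquad\text{so}\qquad\sum_{r<t}\xi^{2(t-1-r)}\bar\Gamma\longrightarrow\varsigma^2.
\]

Fix $N>0$. The norm $\|g_r\|$ is nonincreasing in $r$. By Theorem~\ref{t:spec}(4), the density of $\sigma_r$ thus has norm at most $C_N$ for all $r\ge t-Nn^2$, for either initial law. We use Cauchy--Schwarz for these $r$, and the bound $\Gamma\le Cn^{-2}$ for the others:
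\[
\sum_{r<t}\xi^{2(t-1-r)}\,\E|\Gamma(\sigma_r)-\bar\Gamma|\le CC_Nn^{-1/2}+Ce^{-N/C}.
\]
Let $n\to\infty$ and then $N\to\infty$. The sum of the conditional variances tends to $\varsigma^2$ in $L^1$, as required.
\end{proof}

\subsection{Total variation, entropy and $L^2$}
From now on the deck starts at the identity, and we put
\[
\gamma=\sqrt m\,e^{-c/2},\qquad S(\sigma)=\frac1{\sqrt{mn}}\sum_a\psi(a)\cdot\psi(\sigma(a)).
\]

\begin{theorem}\label{t:tv}
Fix $p\in(0,1)$ and $c\in\R$. For either deck, if $2\lambda t=\log n+c+o(1)$, then
\[
d(t)\to2\Phi(\gamma/2)-1,\qquad\int g_t\log g_t\,d\U\to\frac{\gamma^2}2,\qquad\|g_t-1\|^2\to e^{\gamma^2}-1.
\]
In particular, the overhand shuffle has a cutoff at time $\log n/(2\lambda)$, with a window of order $n^2$, and \eqref{i:tv} holds.
\end{theorem}

\begin{proof}
Let $Z$ be a standard normal variable and let $L(u)=e^{\gamma u-\gamma^2/2}$. We apply Proposition~\ref{p:clt} with $v_a=\psi(a)/\sqrt m$. Since $\xi^tS(\mathrm{id})=\xi^t\sqrt{mn}\to\gamma$, the statistic $S$ converges in law to $Z+\gamma$ under $g_t\U$, and to $Z$ under $\U$.

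For bounded continuous $F$ we have $\E F(Z+\gamma)=\E[F(Z)L(Z)]$. Theorem~\ref{t:spec}(4) says that $\limsup\|g_t\|^2\le e^{\gamma^2}=\E L(Z)^2$. Expanding the square, we obtain
\begin{equation}\label{e:tilt}
\limsup_n\|g_t-F(S)\|^2\le\E\big(L(Z)-F(Z)\big)^2.
\end{equation}
For $F=\min(L,N)$, the right side tends to $0$ as $N\to\infty$. Hence, under $\U$, the density $g_t$ converges in law to $L(Z)$.

The $L^2$ bound makes $|g_t-1|$ and $g_t\log g_t$ uniformly integrable. The first two limits follow from
\[
\tfrac12\E|L(Z)-1|=2\Phi(\gamma/2)-1\qquad\text{and}\qquad\E[L(Z)\log L(Z)]=\gamma^2/2.
\]
Fatou's lemma gives $\liminf\|g_t\|^2\ge e^{\gamma^2}$, and with it the third limit. Since $d(t)$ is nonincreasing, letting $c\to\pm\infty$ proves the cutoff.
\end{proof}

\subsection{Separation and $L^\infty$}
Put $\Lambda(\rho)=S(\rho)/\sqrt{mn}$. By Cauchy--Schwarz, $|\Lambda|\le1$.

\begin{theorem}\label{t:sep}
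Fix $p\in(0,1)$ and $c\in\R$. For either deck, if $\lambda t=\log n+c+o(1)$, then
\[
\max_{\rho\in\Sn}\big|g_t(\rho)-e^{\gamma^2\Lambda(\rho)}\big|\longrightarrow0.
\]
Consequently $\mathrm{sep}(t)\to1-e^{-\gamma^2}$ and $\|g_t-1\|_\infty\to e^{\gamma^2}-1$. In particular, \eqref{i:sep} holds.
\end{theorem}

\begin{proof}
By compactness, it is enough to show that $g_t(\rho_n)\to e^{\gamma^2r}$ along any subsequence on which $\Lambda(\rho_n)\to r$. Write $t=t_1+t_2$ with $|t_1-t_2|\le1$. The symmetry of $K$ gives
\[
g_t(\rho_n)=\int g_{t_1}(\sigma)\,g_{t_2}(\sigma\rho_n^{-1})\,\U(d\sigma).
\]
We have $S(\sigma\rho_n^{-1})=S_v(\sigma)$ for $v_a=\psi(\rho_n(a))/\sqrt m$. Apply Proposition~\ref{p:clt}(2) to linear combinations. It shows that, under $\U$, the pair $(S(\sigma),S(\sigma\rho_n^{-1}))$ converges in law to a centered Gaussian pair $(Z,Z')$ with unit variances and covariance $r$.

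Both $t_1$ and $t_2$ satisfy the hypothesis of Theorem~\ref{t:tv}. We approximate both factors by \eqref{e:tilt}, with $F=\min(L,N)$, and let $n\to\infty$ and then $N\to\infty$. This gives
\[
g_t(\rho_n)\longrightarrow\E[L(Z)L(Z')]=e^{\gamma^2r}.
\]
Finally, $\Lambda(\mathrm{id})=1$. On the path, $\Lambda=-1$ at the reversal of the deck. On the cycle, $\Lambda\to-1$ at the rotation by $\lfloor n/2\rfloor$. The two remaining limits follow.
\end{proof}

\section{Back to the size of the packets}\label{S:8}

We have kept $p$ fixed, and the constants in Sections~\ref{S:5} and~\ref{S:6} deteriorate as it tends to zero. Long packets create a second obstruction to mixing, since two neighbouring cards stay together until the gap between them is cut. This suggests a competition between the time scales $p^2n^2\log n$ and $p^{-1}\log n$, like the one studied by Durrett \cite{Dur} for chromosome reversals. Our estimates do not answer the following question.

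\emph{Does \eqref{i:tv} remain true when $p=p_n\to0$ and $p_n\ge n^{-2/3+\epsilon}$ for some $\epsilon>0$?}

\end{document}
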